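\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newcommand{\C}{\mathscr{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Or}{\mathrm{O}}
\newcommand{\tr}{\mathrm{t}}
\newcommand{\hV}{\widehat V}

\title{Centralizers and simultaneous conjugacy in finite classical groups\\ in polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a finite classical group, or an almost simple group of projective semisimilarities and dualities of a classical geometry. We give polynomial-time algorithms, valid in every characteristic, for the following tasks:
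\begin{itemize}
\item construct the centralizer in $G$ of an arbitrary subgroup;
\item decide whether two tuples of elements are conjugate in $G$, and construct a conjugating element.
\end{itemize}
In the almost simple case we also list the conjugacy classes in time polynomial in their number. The main tool is a polynomial-time isometry test for arbitrary systems of forms over finite fields and over $\Z/p^e\Z$. For $p=2$ the best previous bounds were exponential in the dimension; our algorithm is deterministic in this case.
\end{abstract}

\section{Introduction and background}

Let $G$ be a classical group over a finite field of characteristic $p$. We study three problems.
\begin{enumerate}
\item[(1)] Produce one element from every conjugacy class of $G$.
\item[(2)] For $x_1,\dots,x_k\in G$, find the order, the structure and generators of $C_G(x_1,\dots,x_k)$.
\item[(3)] For $x_1,\dots,x_k,y_1,\dots,y_k\in G$, find $z\in G$ with $z^{-1}x_iz=y_i$ for all $i$, or show that there is none.
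\end{enumerate}
De Franceschi \cite{DF} treated them for $k=1$ in the isometry groups and their special and Omega subgroups. We remove the restriction on $k$, admit outer automorphisms, and prove that the running time is polynomial.

\subsection{Summary of results}

We call an algorithm \emph{efficient} if it has a deterministic version whose running time is polynomial in $p$ and the length of the input, and a randomized version whose running time is polynomial in the length of the input alone. The randomized version can err only through the choice of primitive elements of finite fields, and it does so with exponentially small probability. In characteristic $2$, an efficient algorithm is therefore deterministic and runs in polynomial time. No oracle for discrete logarithms or integer factorization is used.

A \emph{classical product} is a direct product of general linear, unitary, symplectic and orthogonal groups (full isometry groups) over finite fields of characteristic $p$. The groups $\C$, $\Omega$, $\Gamma$ and $Z$ are defined in Section \ref{groups}.

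\begin{theorem}\label{main}
Let $G$ be either
\begin{enumerate}
\item[\rm(a)] a general linear or isometry group $\C$, or its special or Omega subgroup; or
\item[\rm(b)] a group, given by generators, with $\Omega Z/Z\leqslant G\leqslant\Gamma/Z$, where $\Omega Z/Z$ is non-abelian simple.
\end{enumerate}
There are efficient algorithms which solve Problem $(3)$, and which compute the order and a generating set of $C_G(x_1,\dots,x_k)$. If $G=\C$, then this centralizer is an extension of a $p$-group by a classical product, whose factors are also computed. In case {\rm(b)}, Problem $(1)$ can be solved deterministically in time polynomial in the number of classes and the length of the input.
\end{theorem}

We deduce this from a theorem on quadratic maps. If $V$ and $W$ are abelian groups, then $f:V\to W$ is \emph{quadratic} if $\beta_f(u,v):=f(u+v)-f(u)-f(v)$ is biadditive.

\begin{theorem}\label{quad}
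Let $V$ and $W$ be finite abelian $p$-groups, let $A$ be a subring of $\mathrm{End}(V)$ containing $1$, and let $f,f':V\to W$ be quadratic. Let $G=\{g\in A^\times: f(vg)=f(v)\text{ for all }v\}$.
\begin{enumerate}
\item[\rm(i)] $G$ has a normal $p$-subgroup $U$ such that $G/U$ is a classical product.
\item[\rm(ii)] An efficient algorithm computes $|U|$, the factors of $G/U$, and generators of $G$.
\item[\rm(iii)] An efficient algorithm finds $g\in A^\times$ with $f(vg)=f'(v)$ for all $v$, or shows that there is none.
\end{enumerate}
\end{theorem}

This covers isometry of tuples of bilinear, sesquilinear or quadratic forms, degenerate or not, and intersections of isometry groups (Corollary \ref{systems}).

The work of \cite{DF} was completed by De Franceschi, Liebeck \& O'Brien \cite{DLO}, who also treat central quotients. In \cite[\S1.4]{DLO} they identify two steps that are not known to run in polynomial time. Centralizers of unipotent elements are computed by collection, and conjugating elements in symplectic and orthogonal groups of characteristic $2$ by Gr\"obner bases. Our algorithms need neither step.

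For odd $p$, Brooksbank \& Wilson \cite{BW} determined and constructed the isometry group of a system of forms, and Ivanyos \& Qiao \cite{IQ} gave an isometry test, which was extended to $\Z/p^e\Z$ in \cite{GQSS}. For odd $p$, Theorem \ref{quad} and the case $G=\C$ of Theorem \ref{main} are essentially due to these authors. Their method lifts a solution from a semisimple quotient by dividing by $2$, and characteristic $2$ is posed as an open problem in \cite[\S1.4]{IQ}. The best bounds we know for it are recent. Grochow, Ivanyos, Qiao \& Sun \cite[Thm.~1.3]{GIQS} test isometry of $m$-tuples of quadratic forms in $n$ variables over $\F_2$ in time $2^{O((m+n)^{3/2})}$. Sun \cite[App.~A]{Sun} treats alternating forms over $\Z/2^e\Z$ in time $2^{O(en^{7/4}\log(en))}\mathrm{poly}(m)$. Theorem \ref{quad} makes both polynomial.

In Section \ref{reduction} we pass to the ring of adjoints, as in \cite{BW,IQ}, and then shrink that ring by imposing linear conditions. In Section \ref{semisimple} we solve a quotient problem, which concerns single forms over fields. Section \ref{unipotent} contains a standard orbit algorithm for $p$-groups; algorithms of this kind were already applied to forms over $\F_2$ in \cite{GIQS}. The key step is Theorem \ref{lift} in Section \ref{general}: every solution of our quotient problem lifts. Its proof adapts Wall's parametrization of isometries \cite{Wall} and the quasi-reflections over semiperfect rings used by First \cite{First}. In Section \ref{classical} we prove Theorem \ref{main}.

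\subsection{Extending the results}

Case (b) includes every almost simple group with classical socle, apart from those that involve a triality of $\mathrm{P}\Omega^+(8,q)$ or an exceptional graph automorphism of $\Sp(4,2^a)$; see \cite[Thm.~2.1.4]{KL}. We do not obtain efficient algorithms for these two families, where $G_2(q)$ and the Suzuki groups occur as centralizers. Their rank is bounded, so exhaustive search takes time polynomial in $q$.

An analogue of Theorem \ref{quad}(iii) for cubic maps would give an efficient test for graph isomorphism \cite{AS}. We do not claim that the extension in Theorem \ref{quad}(i) splits. The algorithms have not been implemented, and in case (a) the explicit lists of \cite{DF,DLO} remain the way to solve Problem (1).

\section{Preliminaries}

\subsection{Finite classical groups}\label{groups}

We follow \cite[\S2.1]{DF}; maps act on the right. Let $V=F^n$, where $F=\F_{q^2}$ in the unitary case and $F=\F_q$ otherwise. Let $\C$ be $\GL(V)$, or the isometry group of a form $\kappa$ which is non-degenerate alternating, non-degenerate hermitian, or quadratic with non-degenerate polar form. Let $\Omega$ be the corresponding group $\mathrm{SL}$, $\Sp$, $\mathrm{SU}$ or $\Omega^\epsilon$, and let $Z$ be the group of non-zero scalars.

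If there is a form, then $\Gamma$ is the group of its semisimilarities. These are the $\sigma$-semilinear bijections $x$, for $\sigma\in\mathrm{Aut}(F)$, which satisfy $\kappa(ux,vx)=\tau\kappa(u,v)^\sigma$, or $\kappa(vx)=\tau\kappa(v)^\sigma$, for some $\tau\in F^\times$. In the linear case $\Gamma$ is $\Gamma\mathrm L(V)$, extended by the inverse-transpose map if $n\geq3$. Both $\Omega$ and $Z$ are normal in $\Gamma$, and $|\Gamma:\Omega Z|=O(n\log q)$; see \cite[Chap.~2]{KL}.

To treat all cases together, in the linear case we let $\Gamma$ act on $\hV=V\oplus V$. A matrix $g$ acts as $g\oplus g^{-\tr}$, field automorphisms act on coordinates, and the inverse-transpose map swaps the summands. We let $\varepsilon$ be the projection onto the first summand, and put $\kappa((u,u'),(v,v'))=uv'^{\,\tr}+vu'^{\,\tr}$. In the other cases put $\hV=V$ and $\varepsilon=0$. Now $\C$ is always the group of linear isometries of $(\hV,\kappa)$ that commute with $\varepsilon$.

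\subsection{Basic algorithms}

A finite abelian $p$-group is given as a direct sum of cyclic groups, a subgroup or subring by additive generators, and a quadratic map $f$ by the values of $f$ and $\beta_f$ on generators. Subrings need not contain $1$. If $B$ is a subring of a finite ring, then the invertible elements of $1+B$ form a group $(1+B)^\times$. We use the following known algorithms.

\begin{enumerate}
\item[(A1)] Kernels, images and preimages for homomorphisms of finite abelian groups are computed in deterministic polynomial time, by Smith normal forms. We refer to this as linear algebra.
\item[(A2)] An isomorphism between two finite modules over a finite ring is found, or shown not to exist, in deterministic polynomial time \cite{CT}.
\item[(A3)] The radical of a finite $\F_p$-algebra, and an explicit isomorphism from the quotient onto a product of matrix algebras over fields, are computed efficiently \cite{Ron}. So are the roots of a polynomial over a finite field.
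\item[(A4)] An isometry between two non-degenerate alternating, hermitian or quadratic forms over a finite field is found efficiently, or shown not to exist. This is Gram--Schmidt reduction (see \cite{Wil}); the equations that arise are solved by (A3) and \cite{vdW}.
\item[(A5)] Generators for a general linear or isometry group over a finite field $E$ are computed efficiently.
\end{enumerate}
For (A5), the formulas of \cite{Tay87,RT}, supplemented by reflections in the orthogonal case, need a primitive element of $E$ or of its quadratic extension. Shoup \cite{Sho} constructs a set containing one in deterministic time polynomial in $p$ and $\log|E|$. Alternatively, a random set of polynomial size contains one with probability exponentially close to $1$. We try every candidate and keep the matrices that lie in the group.

\begin{lemma}\label{unit}
Let $B$ be a subring of a finite ring $R$, and let $Y$ be a given coset of an additive subgroup of $R$. If $Y=y(1+B)$ for some unknown unit $y$, then a unit in $Y$ can be found in deterministic polynomial time.
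\end{lemma}
\begin{proof}
Let $m$ be the characteristic of $R$. In $\Z/m\Z\times R$, let $\widehat B$ and $\widehat Y$ be the additive groups generated by $\{1\}\times(1+B)$ and $\{1\}\times Y$. Then $\widehat B=\{(\lambda,\lambda+b):\lambda\in\Z/m\Z,\ b\in B\}$ is a ring with identity, and $\widehat Y=(1,y)\widehat B$ is a free $\widehat B$-module of rank one. By (A2) we find a generator of $\widehat Y$. It equals $(1,y)w$ for a unit $w$ of $\widehat B$. Dividing it by its first coordinate gives $(1,y(1+b))$, where $b\in B$ and $1+b$ is invertible.
\end{proof}

\section{Reduction to a ring with involution}\label{reduction}

In Sections \ref{reduction}--\ref{general} we use the notation of Theorem \ref{quad}. For $a\in A$ and quadratic $\varphi$, define $(a\cdot\varphi)(v)=\varphi(va)$; this is a left action. When we search for $g\in A^\times$ with $g\cdot f=f'$, we assume that one exists. This is harmless: the outcome of each step can be checked, and if a step fails, then there is no such $g$.

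\subsection{The ring of adjoints}\label{adjoints}

Put $\beta=\beta_f$, and let
\[
R=\{(a,b)\in A\times A^{\mathrm{op}}:\ \beta(ua,v)=\beta(u,vb)\text{ for all }u,v\in V\}.
\]
Since $\beta$ is symmetric, $(a,b)^*=(b,a)$ defines an involution of $R$. Let $R$ act on $V$ through its first coordinate, so that $\beta(ur,v)=\beta(u,vr^*)$.

Let $H$ be the additive group of pairs $(s,\varphi)$, where $s=s^*\in R$ and $\varphi:V\to W$ is quadratic with $\beta_\varphi(u,v)=\beta(us,v)$. For $r,c\in R$ define
\[
r\cdot(s,\varphi)=(rsr^*,\,r\cdot\varphi),\qquad \rho(s,\varphi)=s,\qquad T(c)=(c+c^*,\ v\mapsto\beta(vc,v)).
\]
The multiplicative monoid of $R$ acts on $H$ by additive maps, and $T:R\to H$ and $\rho:H\to R$ are additive. The definitions give
\begin{equation}\label{rules}
\begin{gathered}
(a+b)\cdot h=a\cdot h+b\cdot h+T(a\rho(h)b^*),\\
a\cdot T(c)=T(aca^*),\qquad T(c^*)=T(c)
\end{gathered}
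\end{equation}
for $a,b,c\in R$ and $h\in H$. (Structures of this type are familiar in hermitian $K$-theory; compare \cite{Vor}.) We write $f$ also for $(1,f)\in H$, and put $N(x)=x\cdot f$. Thus $\rho(N(x))=xx^*$, and
\begin{equation}\label{norm}
\begin{gathered}
N(x+y)=N(x)+N(y)+T(xy^*),\qquad N(xy)=x\cdot N(y),\\
(1+x)\cdot f=f+T(x)+N(x).
\end{gathered}
\end{equation}
If $r\cdot f=f$, then $rr^*=1$. So $g\mapsto(g,g^{-1})$ identifies $G$ with $\{r\in R: r\cdot f=f\}$.

Now suppose that $g\cdot f=f'$ with $g\in A^\times$. The additive group
\[
Y=\{(a,b)\in A\times A^{\mathrm{op}}:\ \beta(ua,v)=\beta_{f'}(u,vb)\text{ for all }u,v\}
\]
equals $(g,g^{-1})R$. By Lemma \ref{unit} we find a unit $(a,b)=(g,g^{-1})r$ in $Y$, where $r\in R^\times$. Put $t=(ba)^{-1}$ and $h=((t,t),\,a^{-1}\cdot f')$. Then $h=r^{-1}\cdot f$. Conversely, if $(r_1,r_2)\in R^\times$ maps $f$ to $h$, then $(ar_1)\cdot f=f'$.

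It remains to compute the stabilizer $G$ of $f$ in $R^\times$, and to find a unit that maps $f$ to a given element $h$ of its orbit.

\subsection{Shrinking the ring}

\begin{proposition}\label{shrink}
In deterministic polynomial time we can compute a $*$-invariant subring $B$ of $R$ such that
\[
G\subseteq 1+B\qquad\text{and}\qquad N(B)\subseteq T(B),
\]
and, given $h\in R^\times\cdot f$, a unit $a\in R$ such that $a^{-1}\cdot h\in(1+B)^\times\cdot f$.
\end{proposition}
\begin{proof}
Suppose that $B$ is a $*$-invariant subring with $G\subseteq1+B$, and that $h=a_0\cdot f$ for an unknown $a_0\in(1+B)^\times$. Initially $B=R$. The group $T(B)$ is invariant under $B$ and $1+B$. By (\ref{norm}), $N$ is additive on $B$ modulo $T(B)$, and
\[
I=\{x\in B:N(x)\in T(B)\}
\]
is a left ideal of $B$. It is computed by linear algebra. If $I=B$, then we stop.

Otherwise $B'=I\cap I^*$ is a proper $*$-invariant subring of $B$. If $1+x\in G$, then $N(x)=-T(x)$, so $x\in I$. Since $G^*=G$, it follows that $G\subseteq1+B'$.

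Let $s=\rho(h)=a_0a_0^*$, and put
\[
Y=\{a\in1+B:\ a\cdot f\equiv h\ \text{ and }\ a^*\cdot(s^{-1}\cdot h)\equiv f\pmod{T(B)}\}.
\]
By the first rule in (\ref{rules}), both conditions are affine in $a$, so $Y$ is computed by linear algebra. Write $a=a_0r$ with $r\in1+B$. The conditions become $r\cdot f\equiv f$ and $r^*\cdot f\equiv f$, that is, $r-1\in I$ and $r^*-1\in I$. Hence $Y=a_0(1+B')$, and Lemma \ref{unit} provides a unit $a=a_0r\in Y$. Now $a^{-1}\cdot h=r^{-1}\cdot f$ with $r\in(1+B')^\times$.

We replace $(B,h)$ by $(B',a^{-1}\cdot h)$ and repeat. This happens at most $\log_p|R|$ times, and the required unit is the product of the units found.
\end{proof}

\section{The semisimple case}\label{semisimple}

Fix $B$ as in Proposition \ref{shrink}. Let $J$ be its largest nilpotent ideal. It contains $pB$, so it is computed by (A3). Bars denote images in the semisimple algebra $\bar B=B/J$, whose identity is $\bar1$. The map $\pi(1+x)=\bar1+\bar x$ is a homomorphism from $(1+B)^\times$ onto $\bar B^\times$, with kernel $1+J$. Define
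\[
D=T(J)+N(J)=\{T(j)+N(z):j,z\in J\}.
\]
By (\ref{rules}) and (\ref{norm}), $D$ is a subgroup of $H$ which is invariant under $B$ and $1+B$, and $\rho(D)\subseteq J$. The quotient problem is to solve $a\cdot f\equiv h\pmod D$.

Let $\Lambda=\{\bar c:c\in B,\ T(c)\in D\}$. Since $T(J)\subseteq D$, we have $T(c)\in D$ exactly when $\bar c\in\Lambda$. The additive group $\Lambda$ satisfies
\begin{equation}\label{param}
\{c-c^*:c\in\bar B\}\subseteq\Lambda\subseteq\{c\in\bar B:c+c^*=0\},\qquad b\Lambda b^*\subseteq\Lambda\quad(b\in\bar B).
\end{equation}
Choose $b_0\in B$ with $\bar b_0=\bar1$. Since $N(B)\subseteq T(B)$, we can find $t\in B$ with $N(b_0)=T(t)$. Put $\theta=\bar t$. Applying $\rho$ gives $\theta+\theta^*=\bar1$.

\begin{lemma}\label{translate}
Let $a\in(1+B)^\times$ and $c\in B$. Then $a\cdot f\equiv f+T(c)\pmod D$ if and only if $\pi(a)\theta\pi(a)^*\equiv\theta+\bar c\pmod\Lambda$.
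\end{lemma}
\begin{proof}
Write $a=1+x$. Since $x-xb_0\in J$, we have $N(x)\equiv N(xb_0)=T(xtx^*)$ modulo $D$. So $a\cdot f\equiv f+T(x+xtx^*)$. On the other hand, modulo $\Lambda$,
\[
\pi(a)\theta\pi(a)^*-\theta=\bar x\theta+\theta\bar x^*+\bar x\theta\bar x^*\equiv\bar x(\theta+\theta^*)+\bar x\theta\bar x^*=\bar x+\bar x\theta\bar x^*.\qedhere
\]
\end{proof}

\begin{proposition}\label{ss}
The group $L=\{\ell\in\bar B^\times:\ell\theta\ell^*\equiv\theta\pmod\Lambda\}$ is a classical product, whose factors and generators can be computed efficiently. Given $\theta'\in\bar B$ such that $s=\theta'+\theta'^*$ is invertible, we can efficiently find $\ell\in\bar B^\times$ with
\begin{equation}\label{eq}
\ell\theta\ell^*\equiv\theta'\pmod\Lambda,
\end{equation}
or show that there is none.
\end{proposition}
\begin{proof}
By (A3), write $\bar B$ as a product of minimal $*$-invariant ideals. Taking $b$ in (\ref{param}) to be their identities shows that $\Lambda$ decomposes accordingly. So we may assume that there is only one ideal.

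If $\Lambda=\{c:c+c^*=0\}$, then (\ref{eq}) is equivalent to $\ell\ell^*=s$. This holds whenever there is a central $\zeta$ with $\zeta+\zeta^*=\bar1$, since $c+c^*=0$ then implies $c=\zeta c-(\zeta c)^*$.

If $\bar B=M_m(E)$, let $\dagger$ be transposition composed with the automorphism that $*$ induces on $E$. There is an invertible matrix $P$ with $P^\dagger=\pm P$ and $c^*P=Pc^\dagger$ for all $c$, and the sign may be taken to be $+$ if the automorphism is non-trivial \cite[\S2]{KMRT}. We find $P$ by linear algebra. Note that $(\ell c\ell^*)P=\ell(cP)\ell^\dagger$ and $c^*P=\pm(cP)^\dagger$. There are three cases.

\medskip\noindent\textbf{Case 1:} $\bar B=S\times S^*$ with $S\cong M_m(E)$. The identity of $S$ serves as $\zeta$. If $s=(s_1,s_1^*)$, then $\ell=(s_1,1)$ is a solution, and $L\cong\GL(m,E)$.

\medskip\noindent\textbf{Case 2:} $\bar B=M_m(E)$, and $p$ is odd or $*$ is non-trivial on $E$. Again $\zeta$ exists. Equation (\ref{eq}) reads $\ell P\ell^\dagger=sP$. It asks for an isometry between two non-degenerate forms which are both hermitian, both alternating, or both symmetric with $p$ odd. So $L$ is unitary, symplectic or orthogonal.

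\medskip\noindent\textbf{Case 3:} $\bar B=M_m(E)$, $p=2$, and $*$ is trivial on $E$. Now $P=\theta P+(\theta P)^\tr$ is alternating, and so is $sP$. By (\ref{param}), $\Lambda P$ consists of symmetric matrices, contains all alternating matrices, and is closed under $M\mapsto bMb^\tr$.

Suppose that some $M\in\Lambda P$ has a non-zero diagonal entry. Taking for $b$ the multiples of matrix units, and using that $E$ is perfect, we see that $\Lambda P$ contains all diagonal matrices, and hence all symmetric matrices. Then (\ref{eq}) reads $\ell P\ell^\tr=sP$, and $L$ is symplectic.

Otherwise $\Lambda P$ is the set of alternating matrices. Then (\ref{eq}) asks for an isometry between the non-degenerate quadratic forms with matrices $\theta P$ and $\theta'P$, and $L$ is orthogonal.

\medskip\noindent In all cases (A4) and (A5) complete the computation.
\end{proof}

\section{The unipotent case}\label{unipotent}

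Let $U=G\cap(1+J)$. The following algorithm is standard (see \cite{Luks,Sch}). We include it to show that it needs no collection and is polynomial in $\log p$.

\begin{proposition}\label{uni}
In deterministic polynomial time we can compute the order and generators of $U$ and, given $h\in f+D$, find $r\in1+J$ with $r\cdot f=h$ or show that there is none.
\end{proposition}
\begin{proof}
Call $g_1,\dots,g_m$ a \emph{pc-sequence} for a $p$-group $K$ if the subgroups $K_l=\langle g_l,\dots,g_m\rangle$ satisfy $K_1=K$, $K_{m+1}=1$ and $|K_l:K_{l+1}|=p$. Refine $J\supset J^2\supset\cdots$ to a chain of additive subgroups $J_l$ with factors of order $p$. Each $J_l$ is an ideal of $J$. Choosing $g_l\in1+(J_l\setminus J_{l+1})$ gives a pc-sequence for $1+J$.

Construct a chain $D=D_0>D_1>\dots>D_d=0$ as follows. The elements $g_l\cdot w-w$, for $w\in D_i$, generate a proper subgroup of $D_i$, because a $p$-group is acting on a non-zero $p$-group. Let $D_{i+1}$ be a subgroup of index $p$ in $D_i$ which contains them. Each $D_i$ is invariant under $1+J$, and the action on $D_i/D_{i+1}$ is trivial.

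Let $U_i=\{g\in1+J:g\cdot f\in f+D_i\}$, so that $U_0=1+J$ and $U_d=U$. The map
\[
\delta:U_i\to D_i/D_{i+1}\cong\F_p,\qquad g\mapsto g\cdot f-f,
\]
is a homomorphism with kernel $U_{i+1}$. Suppose that $g_1,\dots,g_m$ is a pc-sequence for $U_i$. If $\delta=0$, then we keep it. Otherwise let $j$ be maximal with $\delta(g_j)\ne0$. For $l<j$ replace $g_l$ by $g_lg_j^{-e_l}$, where $e_l\equiv\delta(g_l)/\delta(g_j)\pmod p$, and delete $g_j$. By downward induction on $l$, the tails of the new sequence generate the groups $K_l\cap\ker\delta$. So it is a pc-sequence for $U_{i+1}$. After $d$ steps we have a pc-sequence for $U$, and hence $|U|$.

Along the way we maintain $r\in1+J$ with $h_i:=r^{-1}\cdot h\in f+D_i$, starting with $r=1$. Every $g\in1+J$ with $g\cdot f=h_i$ lies in $U_i$ and satisfies $\delta(g)=h_i-f+D_{i+1}$. If this value is not in the image of $\delta$, then there is no solution. Otherwise we choose $g$ with this value, either $1$ or a power of $g_j$, and replace $r$ by $rg$. At the end $r^{-1}\cdot h=f$.
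\end{proof}

\section{The general case}\label{general}

\subsection{Lifting isometries}

When $p=2$, an element that preserves $f$ modulo the radical need not be congruent to an element of $G$. The subgroup $D$ records the obstruction exactly.

\begin{theorem}\label{lift}
If $a\in(1+B)^\times$ and $a\cdot f\equiv f\pmod D$, then there exists $g\in G$ with $g-a\in J$.
\end{theorem}
\begin{proof}
Write $a=1+x$. By (\ref{norm}) there are $j,z\in J$ such that
\begin{equation}\label{hyp}
T(x)+N(x)=T(j)+N(z).
\end{equation}
Applying $\rho$ shows that $\alpha=\bar1+\bar x$ satisfies $\alpha\alpha^*=\bar1$. Hence $\alpha^*\alpha=\bar1$, and
\begin{equation}\label{wall}
\bar x=-\bar x^*\alpha.
\end{equation}
In particular $\bar x\bar B=\bar x^*\bar B$. This right ideal is generated by an idempotent, which lifts to an idempotent $e\in B$. Then $\bar e\bar x=\bar x$ and $\bar e\bar x^*=\bar x^*$, so also $\bar x\bar e^*=\bar x$.

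We have $N(x)=N(x-z)+N(z)+T((x-z)z^*)$. Substituting this in (\ref{hyp}) gives
\[
N(x-z)=T(c_0),\qquad\text{where }c_0=j-x-(x-z)z^*.
\]
Put $u=e(x-z)$ and $c=ec_0e^*$. Then
\[
N(u)=T(c),\qquad eu=u,\qquad \bar u=\bar x,\qquad\bar c=-\bar x.
\]
Since $\bar c\bar B=\bar e\bar B$, there is $w\in B$ with $\bar c\bar w=\bar e$. The element $cwe$ of $eBe$ is congruent to $e$ modulo $J$, so it has an inverse $w'$ in the ring $eBe$. Thus $y=wew'$ satisfies $cy=e$. Define
\[
g=1-u^*y^*u.
\]
By (\ref{rules}) and (\ref{norm}),
\[
N(-u^*y^*u)=(-u^*y^*)\cdot T(c)=T(u^*y^*cyu)=T(u^*y^*u).
\]
Therefore $g\cdot f=f-T(u^*y^*u)+T(u^*y^*u)=f$, and $g\in G$.

Finally, $cy=e$ gives $\bar y^*\bar x^*=-\bar e^*$. By (\ref{wall}), $\bar y^*\bar x=\bar e^*\alpha$. So the image of $g-1$ in $\bar B$ is
\[
-\bar x^*\bar y^*\bar x=-\bar x^*\bar e^*\alpha=-\bar x^*\alpha=\bar x.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{quad}]
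Lemma \ref{translate} with $c=0$ shows that $\pi(G)\leqslant L$, and Theorem \ref{lift} gives equality. Hence $G/U\cong L$, which proves (i).

For each generator $\ell$ of $L$, choose $a$ with $\pi(a)=\ell$. There exists $r\in1+J$ with $ar\in G$, that is, with $r\cdot f=a^{-1}\cdot f$. Proposition \ref{uni} finds one. These elements $ar$ and the generators of $U$ together generate $G$. With Proposition \ref{ss}, this proves (ii).

For (iii), by Section \ref{reduction} we may assume that $h=a_0\cdot f$ for an unknown $a_0\in(1+B)^\times$. Since $N(B)\subseteq T(B)$, we can find $c\in B$ with $h=f+T(c)$. For $\theta'=\theta+\bar c$, the element $\theta'+\theta'^*=\pi(\rho(h))$ is invertible. By Lemma \ref{translate} and Proposition \ref{ss}, we find $a\in(1+B)^\times$ with $a\cdot f\equiv h\pmod D$.

Now $(a_0^{-1}a)\cdot f\equiv f\pmod D$. By Theorem \ref{lift} there is $g\in G\cap a_0^{-1}a(1+J)$. The element $a_0g$ lies in $a(1+J)$ and maps $f$ to $h$. So the equation $r\cdot f=a^{-1}\cdot h$ has a solution $r\in1+J$. Proposition \ref{uni} finds one, and $ar$ maps $f$ to $h$.
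\end{proof}

\subsection{Systems of forms}

A \emph{system} on a finite abelian $p$-group $V$ consists of endomorphisms $x_1,\dots,x_k$, a biadditive map $\gamma:V\times V\to W_1$ and a quadratic map $Q:V\to W_2$, where $W_1,W_2$ are finite abelian $p$-groups. An isomorphism onto a second system is an automorphism $g$ of $V$ with $g^{-1}x_ig=x_i'$, $\gamma'(ug,vg)=\gamma(u,v)$ and $Q'(vg)=Q(v)$.

Several forms are combined into one map by taking the direct sum of their targets. If $V$ is a module over a finite commutative ring, we force $g$ to be linear by including the multiplications by generators of that ring among the $x_i$.

\begin{corollary}\label{systems}
The automorphism group of a system is an extension of a $p$-group by a classical product. Its order, factors and generators can be computed efficiently. An isomorphism between two systems can be found efficiently, or shown not to exist.
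\end{corollary}
\begin{proof}
Let $A$ be the ring of endomorphisms of $V$ that commute with every $x_i$, acting diagonally on $V\oplus V$. The map $\varphi(u,v)=(\gamma(u,v),Q(u))$ is quadratic, and its stabilizer in $A^\times$ is the automorphism group. Define $\varphi'$ similarly for the second system. By (A2), find $g_0$ with $g_0^{-1}x_ig_0=x_i'$ for all $i$, if there is one. The isomorphisms are the maps $ag_0$ with $a\in A^\times$ and $a\cdot(g_0\cdot\varphi')=\varphi$. Apply Theorem \ref{quad}.
\end{proof}

\section{Centralizers and conjugacy classes in classical groups}\label{classical}

We return to the notation of Section \ref{groups} and prove Theorem \ref{main}. Write $\mathbf x=(x_1,\dots,x_k)$ and $\mathbf y=(y_1,\dots,y_k)$. In the first two subsections the entries may be arbitrary elements of $\Gamma$.

\subsection{Isometry groups}

Consider the system on $\hV$ formed by scalar multiplication, $\varepsilon$, $\kappa$ and the additive maps $x_1,\dots,x_k$. Its automorphism group is $C:=C_\C(\mathbf x)$. Its isomorphisms onto the corresponding system for $\mathbf y$ are the elements $z\in\C$ with $\mathbf x^z=\mathbf y$. So Corollary \ref{systems} gives the structure, order and generators of $C$, and an element $z_0\in\C$ with $\mathbf x^{z_0}=\mathbf y$ if there is one. The set of all such elements is $Cz_0$.

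\subsection{Special and Omega groups}\label{special}

If a computable homomorphism on $C$ has an image of polynomial size, then we can list the image together with preimages. Schreier's lemma then gives generators for the preimage of any subgroup.

In the orthogonal case we apply this to the determinant and the spinor norm (the Dickson invariant if $q$ is even), both computed as in \cite[\S2.1]{DF}. The image has order at most $4$. We obtain the centralizers in $\mathrm{SO}$ and $\Omega$, and we can decide whether $Cz_0$ meets these groups and, if so, find an element in the intersection. In the symplectic case $\Omega=\C$.

In the linear and unitary cases the determinant may have a large image. Regard it as a map $\C\to Z\cap\C$; it commutes with conjugation by $\Gamma$. Let $Z_0=Z\cap C$. Then
\[
Z_0^n\leqslant\det C\leqslant Z_0.
\]
Each $x_i$ acts on $Z$ as a known power map, so $|Z_0|$ is a greatest common divisor of known integers. The group $Z_0/Z_0^n$ has order $d=\gcd(n,|Z_0|)$, and we compute in it by means of the map $\lambda\mapsto\lambda^{|Z_0|/d}$.

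If $Cz_0$ meets $\Omega$, then $\det z_0\in Z_0$, and we can find $c\in C$ with $\det(cz_0)\in Z_0^n$. Among the roots of $t^n-\det(cz_0)$ we then find some $\lambda\in Z_0$. Now $\lambda^{-1}cz_0\in\Omega\cap Cz_0$.

Similarly, take Schreier generators for $C_1=\{c\in C:\det c\in Z_0^n\}$, and multiply each by an element of $Z_0$ so that it has determinant $1$. Together with the at most $n$ elements of $Z_0\cap\Omega$, they generate a subgroup $K\leqslant C\cap\Omega$ with $KZ_0=C_1$. Hence $K=C\cap\Omega$. Its order is $|C|/(|Z_0^n|\,|C:C_1|)$. This proves Theorem \ref{main} in case (a).

\subsection{Almost simple groups}\label{almost}

Let $S=\Omega Z/Z\leqslant G\leqslant\Gamma/Z$, and represent elements of $G$ by preimages in $\Gamma$. An element lies in $\Omega Z$ if and only if it is a linear map $g$ of $V$ and $\lambda^{-1}g\in\Omega$ for some root $\lambda$ of $t^n-\det g$. Since $|G:S|=O(n\log q)$, we can therefore list a transversal for $S$ in $G$. Treating the cosets in turn, it suffices to compute centralizers and conjugating elements in $S$.

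Call $(\lambda_1,\dots,\lambda_j)\in Z^j$ \emph{admissible} if some $\omega\in\Omega$ satisfies $x_i^\omega=y_i\lambda_i$ for all $i\leq j$.

\begin{lemma}\label{count}
For each $j$ there are at most $n^4$ admissible $j$-tuples.
\end{lemma}
\begin{proof}
Let $K=\langle x_1,\dots,x_j\rangle$, and let $\widehat C$ be the subgroup of $\Omega$ that centralizes $KZ/Z$. The number of admissible tuples is $0$ or $|\widehat C:C_\Omega(K)|$. For $\omega\in\widehat C$ and $x\in K$, put $\chi_\omega(x)=x^{-1}x^\omega$. This lies in $Z\cap\Omega$, which has order at most $n$. The function $\chi_\omega$ determines the coset $C_\Omega(K)\omega$.

Let $K_0=K\cap\GL(V)$. The quotient $K/K_0$ embeds in $\mathrm{Aut}(F)\times\Z/2\Z$, so it has two generators. Hence $\chi_\omega$ is determined by its restriction to $K_0$ and two further values. For $x\in K_0$ we have $x^{-1}\omega x=\chi_\omega(x)^{-1}\omega$. So $\omega\in M_n(F)$ is a common eigenvector for the conjugation action of $K_0$. Eigenvectors for distinct characters are linearly independent, so there are at most $n^2$ restrictions.
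\end{proof}

In an admissible tuple, $x_i^{-1}y_i\lambda_i\in\Omega$. This leaves at most $n$ candidates for $\lambda_i$, which we find by extracting $n$-th roots. We list the admissible $j$-tuples for $j=1,\dots,k$ in turn, testing each extension of an admissible tuple by Section \ref{special}. By Lemma \ref{count} this takes at most $kn^5$ tests, and it provides a conjugating element for every admissible tuple.

The images of $\mathbf x$ and $\mathbf y$ are conjugate under $S$ exactly when there is an admissible $k$-tuple. If $\mathbf y=\mathbf x$, then the conjugating elements found, together with $C_\Omega(\mathbf x)$, generate the preimage in $\Omega$ of the centralizer in $S$. The order of this preimage is $|C_\Omega(\mathbf x)|$ times the number of admissible $k$-tuples. This settles Problems (2) and (3) in case (b).

\subsection{Representatives for conjugacy classes}

Let $\beta$ be $\kappa$, or its polar form if $\kappa$ is quadratic. A \emph{chain} for $x\in\Gamma$ is a sequence $v,vx,\dots,vx^{m-1}$ of eigenvectors of $\varepsilon$ whose span is $x$-invariant. The next lemma is a semilinear version of the decomposition in \cite[\S3.1]{DF}; the argument follows \cite{QSS}.

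\begin{lemma}\label{chains}
For every $x\in\Gamma$, the space $\hV$ is an orthogonal direct sum of subspaces, each with a basis consisting of at most two chains.
\end{lemma}
\begin{proof}
Split $\hV$ as far as possible into orthogonal summands invariant under $x$ and $\varepsilon$, and let $M$ be a summand. The ring $R_M$ of linear maps of $M$ that commute with $x$ and $\varepsilon$ is closed under taking adjoints with respect to $\beta$. It has no self-adjoint idempotents except $0$ and $1$. The same holds modulo its radical: if $r$ maps to a self-adjoint idempotent, then a power of $rr^*$ is a self-adjoint idempotent with the same image.

Hence the semisimple quotient of $R_M$ is $E\times E$ or $M_m(E)$ for a field $E$. In the latter case $m\leq2$, since the form that defines the involution has a non-degenerate subspace of dimension $1$ or $2$. So $M$ is a direct sum of at most two subspaces that are invariant and indecomposable under $x$ and $\varepsilon$.

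A finite-dimensional space is a direct sum of cyclic subspaces for any semilinear map \cite[Chap.~3]{Jac}. We apply this to $x$ on the eigenspaces of $\varepsilon$ or, if $x$ swaps these, to $x^2$ on one of them. It shows that each indecomposable subspace has a chain as a basis.
\end{proof}

In such a basis $\varepsilon$ is diagonal, and $x$ is determined by $\sigma$ and the coordinates of each $vx^m$ in its own chain. By the relation $\beta(ux,wx)=\tau\beta(u,w)^\sigma$, the form $\beta$ is determined by $\tau$ and the values $\beta(vx^i,w)$, where $v$ and $w$ begin chains in the same summand. A quadratic form requires in addition the values $\kappa(v)$. The lengths and grouping of the chains take $O(n)$ bits. So we can write down $q^{O(n)}$ triples $(x',\varepsilon',\kappa')$ which include, up to a change of basis, $(x,\varepsilon,\kappa)$ for every $x\in\Gamma$.

For each triple, use Corollary \ref{systems} to seek a linear isomorphism from $(\varepsilon',\kappa')$ to $(\varepsilon,\kappa)$. If there is one, transport $x'$ by it, and keep the result if it lies in $\Gamma$. The resulting list meets every orbit of $\C$ on $\Gamma$. After conjugating it by a transversal for $\Omega Z$ in $\C Z$, we have a list that meets every orbit of $\Omega$. We keep the elements whose images lie in $G$, and remove conjugate duplicates by Section \ref{almost}. This solves Problem (1) deterministically, in time $q^{O(n)}$ once the transversal for $S$ in $G$ is known.

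It remains to compare $q^n$ with the number $\mathrm k(G)$ of classes. The simply connected group of Lie type that covers $S$ has $q^r$ semisimple classes, where $r\geq(n-1)/2$ is the rank of the algebraic group \cite[Thm.~3.7.6]{Car}. Its centre has order at most $\max(n,4)$. Hence
\[
\mathrm k(G)\geq\frac{\mathrm k(S)}{|G:S|}\geq\frac{q^r}{O(n^2\log q)}.
\]
Since also $\mathrm k(G)\geq2$, we have $\mathrm k(G)\geq q^{cn}$ for an absolute constant $c>0$. This completes the proof of Theorem \ref{main}. \qed

\end{document}
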